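# Zannier's conjecture on torsion fibres for elliptic curves and CM abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zannier conjectured that the torsion points of an abelian variety $A/K$ that lift to $K(A_{\rm tors})$-points of a ramified cover are not Zariski dense. We prove this for all elliptic curves and all CM abelian varieties over number fields. We also prove that every abelian variety over a number field has the weak Hilbert property over its torsion field.

## 1. Introduction

Let $A\neq0$ be an abelian variety over a number field $K$, and let $L=K(A_{\rm tors})$. A *cover* is a finite surjective $K$-morphism $\pi:Y\to A$ with $Y$ normal and geometrically irreducible. Put
$$\mathcal T(\pi)=\pi(Y(L))\cap A_{\rm tors}.$$

**Conjecture (Zannier [Za, §2]).** If $\pi$ is ramified, then $\mathcal T(\pi)$ is not Zariski dense in $A$.

Zannier states this for dominant rational maps of finite degree, with the conclusion that density forces $\pi$ to be birational to an isogeny. The two forms are equivalent by normalization and the Serre–Lang theorem.

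### Previous results

Dvornicich and Zannier [DZ] proved the analogue for $\mathbb G_m^n$. Zannier [Za] notes that their argument fails "already for elliptic curves".

Zannier [Za] and Corvaja–Demeio–Javanpeykar–Lombardo–Zannier [CDJLZ, §6] construct, for suitable covers, *some* torsion points $x$ whose fibres have no $K(x)$-point.

Over the whole torsion field, the best result I know is due to Bary-Soroker, Fehm and Petersen [BFP, Theorem 1.7]. For an elliptic curve $E/\mathbb Q$ and an abelian variety $A/\mathbb Q$, they show that $E$ has the weak Hilbert property over $\mathbb Q(A_{\rm tors})$. This property means that the rational points lifting to none of finitely many given ramified covers are Zariski dense. They present this as a partial result towards the conjecture. I know of no nonzero abelian variety for which the conjecture itself had been proved.

### New results

**Theorem A.** Zannier's conjecture holds in each of the following cases.

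1. $A$ is an elliptic curve over an arbitrary number field.
2. $A$ is isogenous over $\bar K$ to $A_{\rm cm}\times E^r$, where $A_{\rm cm}$ is zero or has complex multiplication, $r\ge0$, and $E$ is an elliptic curve with infinitely many supersingular places.

By Elkies [El], case 2 allows every $E$ defined over a number field with a real place. As an example of case 1, a rational function with a simple zero on an elliptic curve takes square values in the torsion field at only finitely many torsion points.

**Theorem B.** Let $A$ be arbitrary and $\pi$ ramified. There is $p_0$ such that, for every finite set $\Sigma$ of primes $\ge p_0$, the points of $\mathcal T(\pi)$ whose orders have all their prime factors in $\Sigma$ are not Zariski dense. Consequently $A$ has the weak Hilbert property over $K(A_{\rm tors})$.

Call a cover *fully ramified* if it has no nontrivial étale subcover over $\bar K$. This is Zannier's condition (PB).

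**Corollary C.** Let $A$ be as in Theorem A and let $\pi$ be fully ramified. Then $\pi^{-1}(x)$ is irreducible over $L$ for all torsion points $x$ outside a proper closed subset.

I do not prove the conjecture for all abelian varieties.

### Method

The starting point is the key idea of Checcoli and Dill [CD]. An action on $d$ points kills $d!$-th powers, and by the $p$-adic exponential these powers fill out a congruence subgroup of the Galois image. We apply this to the stabilizer of a varying torsion point (Lemma 2.1).

For Theorems A(2) and B we then combine congruences for central Galois elements, as in Amoroso–Zannier [AZ] and Habegger [Ha], with Yuan's equidistribution theorem. This combination was used for other problems by Ferraguti–Pagano [FP] and Ji–Song–Xie [JSX].

A general elliptic curve is not known to have infinitely many supersingular places, so no central Frobenius element is available. The main new ingredient, Proposition 4.1, replaces it. It applies the arithmetic Hodge index theorem to the fibre products of $Y$ with its torsion translates. Summing over the translates makes the archimedean interaction nonnegative.

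### Conventions

We enlarge $K$ freely, since this only enlarges $\mathcal T(\pi)$. We write $x_p$ for the $p$-primary part of a torsion point $x$, and $A_{p'}$ for the prime-to-$p$ torsion. A sequence is *generic* if each proper closed subset contains only finitely many of its terms. Every dense set of algebraic points contains a generic sequence.

For a cover $\pi$, let $\Gamma_0$ be the normal subgroup of the geometric monodromy group generated by the local monodromies around the branch divisor. Its orbits on a fibre define the maximal étale subcover. So $\pi$ factors as a fully ramified cover, of degree equal to the orbit size, followed by an isogeny. In particular, $\pi$ is fully ramified if and only if $\Gamma_0$ is transitive. This property is preserved by pull-back along isogenies and translations.

*Proof of Corollary C from Theorem A.* For $0<r<\deg\pi$, consider the normalized finite scheme over $A$ that generically parametrizes $r$-element subsets of the fibres. The transitive group $\Gamma_0$ fixes no such subset, so each geometric component is ramified. A reducible unramified fibre gives an $L$-point on one of these schemes. Apply Theorem A to their components. ∎

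## 2. The level of a lifted torsion point

Fix a prime $p$ and put $M=\operatorname{End}(T_pA)$. For a closed subgroup $\Gamma\subset M^\times$, put $\Gamma(m)=\Gamma\cap(1+p^mM)$. Since $\Gamma$ is a $p$-adic Lie group, there is $m_0\ge2$ with
$$\Gamma(m)=\exp\big(p^m(\operatorname{Lie}\Gamma\cap M)\big)\qquad(m\ge m_0).$$
For $X\in p^2M$ we have $\exp X-1=UX$ with $U\in M^\times$. Hence $\exp X$ fixes a $p$-primary torsion point if and only if $X$ kills it.

Put
$$G_p=\operatorname{Gal}(L/K(A_{p'}))\subset M^\times,\qquad F_m=K(A[p^m],A_{p'}).$$

**Lemma 2.1.** Let $A'\subset A$ be an abelian subvariety, $\pi:Y\to A'$ a cover of degree $d$, and $b=v_p(d!)$. There is $a\ge b$ with the following property. Suppose that $y\in Y(L)$, that $x=\pi(y)$ is torsion, and that $p^bx'=x$. Then every $g\in G_p(a)$ fixing $x'$ fixes $y$. In particular, if $p^kx_p=0$, then $y\in Y(F_{k+a})$.

*Proof.* Take $a=m_0+b$ and write $g=\exp X$, so that $Xx'_p=0$. Then $g_1=\exp(X/d!)$ lies in $G_p$, and $(X/d!)x_p=(p^b/d!)Xx'_p=0$. Thus $g_1$ fixes $x$ and permutes the at most $d$ points of $Y(L)$ above it. So $g=g_1^{d!}$ fixes $y$. ∎

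Let $v\mid p$ be a place of $\bar K$, with additive valuation $\nu$ normalized by $\nu(p)=1$. Let $\breve K$ be the completed maximal unramified extension of $K_v$, and $e$ its absolute ramification index. Let $I\subset M^\times$ be the image of inertia. Sen's theorem [Sen] gives an integer $c_0$ such that the upper ramification groups satisfy
$$I(n+c_0)\subset I^{en}\subset I(n-c_0)\qquad(n\gg0).$$

**Lemma 2.2.**

(a) For each $j$ there is $\rho<1$ such that, for large $m$, we have $|\tau\lambda-\lambda|_v\le\rho$ for all $\tau\in I(m-j)$ and all integers $\lambda$ of $\breve K(A[p^m])$.

(b) If $A$ is an elliptic curve without CM, there is $c$ such that the different of $\breve K(x)/\breve K$ has valuation at least $k-c$ for every $x$ of exact order $p^k$.

*Proof.* (a) Put $J=I/I(m)$ and $u=e(m-j-c_0)$. Then $\tau\in J^u=J_{\psi(u)}$, where Herbrand's function satisfies
$$\psi(u)=\int_0^u[J:J^t]\,dt\ \ge\ \frac{e|J|}{[I(m-j-2c_0-1):I(m)]}.$$
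The last index is bounded independently of $m$, and $\nu(\tau\lambda-\lambda)\ge\psi(u)/(e|J|)$.

(b) We first check that $\operatorname{Lie}I$ kills no nonzero vector. For this we may assume semistable reduction. In the supersingular and multiplicative cases, the $p$-primary torsion is finite over every finite extension of $\breve K$, which gives the claim. In the ordinary case, such a vector would span a Galois-stable complement to the rational Tate module of the formal group. This forces CM [Se1, Ch. IV, A.2.4].

By compactness there is therefore $c_1$ such that, for every $x$ of order $p^k$, some $X\in\operatorname{Lie}I\cap M$ gives $Xx$ order at least $p^{k-c_1}$. Hence $|I(m)x|\ge p^{k-m-c_1}$ for $m\ge m_0$. By the conductor–discriminant formula, the valuation of the different is
$$\frac1e\int_{-1}^\infty\Big(1-\frac1{|I^tx|}\Big)dt\ \ge\sum_{n_0\le n\le k-c_0-c_1}\big(1-p^{\,n+c_0+c_1-k}\big)=k-O(1),$$
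where $n_0$ is a constant. ∎

## 3. Proofs of Theorems B and A(2)

**Lemma 3.1.** Let $\pi:Y\to A'$ be a cover of an abelian subvariety of $A$. There is $p_0$ such that $A$ has good reduction above all $p\ge p_0$, and the following holds for each place $v$ of $\bar K$ above such a prime.

Let $K'/K$ be finite, $q\ge1$ an integer, and $\rho<1$. Let $\alpha:A'\to A'$ be an isogeny followed by a translation. Let $(y_i)$ be a generic sequence above torsion points $x_i$, with $y_i$ rational over a Galois extension $L_i/K'$. Suppose that $\sigma_i\in\operatorname{Gal}(L_i/K')$ is central, preserves $|\cdot|_v$, and satisfies
$$\sigma_ix_i=\alpha(x_i),\qquad |\sigma_i\lambda-\lambda^q|_v\le\rho\quad(\lambda\in L_i,\ |\lambda|_v\le1).$$
Then there is a finite morphism $\tilde\alpha:Y\to Y$ over $\bar K$ with $\pi\tilde\alpha=\alpha\pi$.

*Proof.* Let $f$ generate $K(Y)/K(A')$, with minimal polynomial $P$. Let $\xi$ be the valuation of $\mathbb C_v(A')$ given by the generic point of the special fibre. Choose $p_0$ so that $P$ has $\xi$-integral coefficients and unit discriminant. Since $\alpha$ preserves $\xi$, the same holds for $\alpha^*P$.

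After passing to a subsequence, the points $(y_i,\sigma_iy_i)$ form a generic sequence on the normalization $Z$ of one component of $\{(y,y'):\pi y'=\alpha\pi y\}$. Let $f_1,f_2$ be the pull-backs of $f$ by the two projections.

Pull back a canonically metrized symmetric ample line bundle by the finite map $Z\to A'$, $(y,y')\mapsto\pi y$. Both $Z$ and our points have height zero for it. By Yuan's theorem [Yu, Theorem 3.1], their Galois orbits equidistribute on the Berkovich space $Z^{\rm an}_{\mathbb C_v}$. Here we take orbits over a fixed number field containing $K'$ over which $Z$ is defined. The limit is the Chambert-Loir measure [CL], which gives positive mass to every point above $\xi$.

Since $\sigma_i$ is central, $f_2=\sigma_i(f_1)$ at every point of the $i$-th orbit. Applying the congruence to $f_1$ or to $1/f_1$ gives
$$|f_2-f_1^q|\le\rho\max(1,|f_1|)^{q+1}$$
at these points. This condition is closed away from the poles, so it holds at every point above $\xi$. Hence $|f_2-f_1^q|<1$ for every extension of $\xi$ to $\mathbb C_v(Z)$.

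Extend $\xi$ to an algebraic closure of $\mathbb C_v(Y)$. All conjugates of $f_2$ over $\mathbb C_v(Y)$ then have the same residue. They are roots of $\alpha^*P$, whose roots have distinct residues. So $f_2\in\mathbb C_v(Y)$, and the first projection $Z\to Y$ is an isomorphism. ∎

### Reduction to a finite stabilizer

Let $\pi:Y\to A$ be ramified, with branch divisor $B$. Let $A_0$ be the identity component of the stabilizer of $B$, and $A'$ a complementary abelian subvariety. The preimage of $A\setminus B$ in $A_0\times A'$ has the form $A_0\times(A'\setminus B')$, so its fundamental group is a product. Pulling back by $[(\deg\pi)!]$ on $A_0$ kills the monodromy of the first factor. We obtain an isogeny $\beta:A_0\times A'\to A$ with
$$\beta^*Y=\coprod_jA_0\times Y_j,$$
where the $Y_j\to A'$ are covers.

Each $A_0\times Y_j$ is étale and surjective over $Y$. So the branch locus $B_j$ of $Y_j$ satisfies $\beta(A_0\times B_j)=B$. It is therefore nonempty and has finite stabilizer.

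Now $L$-points of $Y$ above torsion points lift to $L$-points of $\beta^*Y$ above torsion points. The order can be kept if it is prime to $\deg\beta$. Thus a counterexample to either theorem gives the following situation, with orders supported on $\Sigma$ in the case of Theorem B:

$(*)$ $\pi:Y\to A'$ is a ramified cover whose branch locus has finite stabilizer, and $(y_i)$ is a generic sequence in $Y(L)$ above torsion points $x_i$.

**Proposition 3.2.** In situation $(*)$, for each $p\ge p_0$ the orders of the $x_{i,p}$ are bounded.

*Proof.* Let $V\subset T_pA\otimes\mathbb Q_p$ be the subspace killed by $\operatorname{Lie}I_v$ for all places $v\mid p$ of $\bar K$. It is Galois-stable. The character $\det V$ has finite order on each inertia group and is unramified almost everywhere. By class field theory it has finite order. But the Frobenius eigenvalues on $V$ have complex absolute value greater than $1$. So $V=0$.

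Suppose the proposition fails. Along a subsequence we have $x_{i,p}=p^{-k_i}u_i\bmod T_pA$, with $k_i\to\infty$ and $u_i\to u\ne0$ in $T_pA$. Choose $v\mid p$ and $X\in\operatorname{Lie}I_v\cap M$ with $Xu\neq0$. Choose $j$ so that the order of $t=p^{-j}Xu\bmod T_pA$ exceeds the order of the stabilizer of the branch locus.

For large $i$, the element $\sigma_i=\exp(p^{k_i-j}X)$ comes from inertia at $v$, which acts trivially on $A_{p'}$. It satisfies $\sigma_ix_i=x_i+t$, so $t\in A'$.

By Lemma 2.1, $y_i$ is rational over $L_i=F_{k_i+a}$. Put $K'=K(A[p^{j+a}])$. Elements of $1+p^{k_i-j}M$ and $1+p^{j+a}M$ commute modulo $p^{k_i+a}$, so $\sigma_i$ is central in $\operatorname{Gal}(L_i/K')$. Lemma 2.2(a) gives the congruence with $q=1$.

By Lemma 3.1, translation by $t$ lifts to an automorphism of $Y$. It therefore preserves the branch locus, contradicting the choice of $j$. ∎

*Proof of Theorem B.* Take $p_0>\deg\beta$ valid for all the $Y_j$. A generic sequence has unbounded order, so Proposition 3.2 gives the first assertion.

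For the second, take finitely many ramified covers by normal $L$-varieties. Those that are not geometrically irreducible have no $L$-points. The others descend to a number field in $L$. For $p$ large, the points of the dense set $A[p^\infty]$ that lift to one of them lie in a proper closed subset. The remaining points are dense. ∎

*Proof of Theorem A(2).* The conjecture is invariant under isogeny, by pulling back covers as above. So assume that $A$ is a product of $E^r$ and of abelian varieties with CM by maximal orders, with all endomorphisms defined over $K$. Suppose we are in situation $(*)$.

Choose $v\mid p$ with $p\ge p_0$, supersingular for $E$ if $r>0$. By Proposition 3.2 we may assume that $x_{i,p}=t$ is constant. By Lemma 2.1, all $y_i$ are rational over one field $F_m$. This field is unramified at $v$ over $K'=K(A[p^m])$.

The Frobenius endomorphism of each CM factor lifts to characteristic zero, by Shimura–Taniyama. A power of the Frobenius of a supersingular curve is an integer. So some positive power $\sigma$ of the Frobenius element of $\operatorname{Gal}(F_m/K')$ acts on $A_{p'}$ as an endomorphism $\varphi$ of $A$ lifting the $q$-power Frobenius, with $q>1$.

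It follows that $\sigma$ is central and that $\varphi$ preserves $A'$. Moreover $\sigma x_i=\alpha(x_i)$ for $\alpha(x)=\varphi(x)+t-\varphi(t)$. Lemma 3.1 gives a lift $\tilde\alpha$.

Let $\mathcal L$ be an ample line bundle on $A'$ over $K$. Then $\alpha^*\mathcal L$ is numerically equivalent to $q\mathcal L$, as one checks on the reduction. Put $g=\dim A'$, and let $\mathcal R\ne0$ be the ramification divisor of $\pi$. Since $\alpha$ is étale, $\mathcal R\ge\tilde\alpha^*\mathcal R$. As $\deg\tilde\alpha=q^g$, the projection formula gives
$$\mathcal R\cdot(\pi^*\mathcal L)^{g-1}\ \ge\ \tilde\alpha^*\mathcal R\cdot(\pi^*\mathcal L)^{g-1}=q\,\mathcal R\cdot(\pi^*\mathcal L)^{g-1}>0.$$
This contradicts $q>1$. ∎

## 4. An energy inequality on covers of elliptic curves

Let $E/K$ be semistable, with invariant differential $\omega$. Let $\pi:Y\to E$ be fully ramified of degree $d\ge2$. Choose a generator $f$ of $K(Y)/K(E)$. Choose a finite Galois-stable set $B\subset E(\bar K)$ outside which the minimal polynomial of $f$ has regular coefficients and nonzero discriminant. Constants in this section depend only on these data.

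Sums $\sum_v$ run over the places of a sufficiently large number field $F$, with weights $[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Absolute values extend the standard ones on $\mathbb Q$. At finite places we work with Berkovich curves over $\mathbb C_v$.

At a finite place, let $z$ be the standard formal group parameter of a minimal model. It identifies the kernel of reduction $\hat E$ with the open unit disc. At an infinite place, let $z=\int\omega$. Then $dz=c_v\omega$ at $0$, with $|c_v|=1$ for almost all $v$. Write $U(x,r)=x+\{|z|<r\}$.

For $v\mid\ell$ we use two standard facts. A nonzero torsion point $h\in\hat E$ has $|z(h)|\ge\ell^{-1/(\ell-1)}\ge1/2$. Also, Weierstrass preparation for $[\ell^j](z)/z$ gives
$$\sum_{0\ne h\in\hat E[\ell^j]}-\log|z(h)|=j\log\ell.\tag{1}$$

For torsion points $x\notin B$, there are radii $0<r_v(x)\le1$ such that $\pi$ splits over the embedded disc $U(x,r_v(x))$ and
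$$\sum_v\log\frac1{r_v(x)}=O(1).\tag{2}$$
To see this, let $\lambda_{B,v}\ge0$ be Weil functions for $B$. Consider quantities of the form $\exp(C\lambda_{B,v}(x)+C_v)$, with $C_v=0$ for almost all $v$. The coefficients of the minimal polynomial and its inverse discriminant are bounded by such a quantity, on a disc about $x$ whose radius is the inverse of such a quantity. Hensel's lemma, or Rouché's theorem, splits the polynomial on a smaller disc of the same form. Finally, $\sum_v\lambda_{B,v}(x)$ is a height, hence bounded on torsion points.

Now let $\ell$ be a prime, $H=E[\ell^j]$ and $N=|H|$. Let $T$ be a coset of $H$ in $E_{\rm tors}$.

- A *weight* is a function $w:\pi^{-1}(T)\to[-1,1]$ that vanishes above $B$. We write $\|w\|$ for its Euclidean norm.
- A weight is *balanced* if its sum on each fibre is zero.
- For $v\mid\ell$ and $1/2<\rho\le1$, a weight is *$(v,\rho)$-flat* if it is constant on each connected component of $\pi^{-1}U(x,\rho)$, for all $x\in T$.

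Put
$$\gamma_v(\rho)=\sum_{0\ne h\in H\cap U(0,\rho)}\log\frac{\rho}{|z(h)|}.$$

**Proposition 4.1.** There is a constant $C_*$, independent of $\ell$, $j$ and $T$, with the following property. Let $w$ be a balanced weight with $\|w\|^2\ge N/4$, and let $1/2<\rho\le1$. Suppose that for every $v\mid\ell$ there is a $(v,\rho)$-flat weight $w_v$ with $\|w-w_v\|\le\|w\|/4$. Then
$$\gamma:=\min_{v\mid\ell}\gamma_v(\rho)\le C_*.$$

*Proof.* By (1) we have $\gamma\le\log N$, so we may assume that $N$ is large.

**Step 1: the Hodge index theorem.** For $t\in H$, let $X_t$ be the normalization of
$$\{(y,y')\in Y^2:\pi y'=\pi y+t\},$$
with the map $\psi(y,y')=\pi y$ to $E$. For $P=(y,y')$ above $T$, put $a_P=w(y)w(y')$. The divisor $D_t=\sum a_PP$ on $X_t$ has degree zero, and $\psi$ is unramified on its support.

Call $t$ *regular* if $t\notin B-B$. Only $O(1)$ values of $t$ are irregular. For regular $t$ the two covers have disjoint branch loci. The monodromy then contains $\Gamma_0\times\Gamma_0$, so $X_t$ is connected.

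For regular $t$, let $g$ be the potential of $D_t$ at $v$. It is harmonic off the support, equals $-a_P\log|\zeta_P|+O(1)$ near $P$, and is unique up to a constant. Here $\zeta_P$ is a local parameter with $d\zeta_P=\psi^*\omega$ at $P$. Define
$$\mathcal E_v(D_t)=\sum_Pa_P\lim_{Q\to P}\big(g(Q)+a_P\log|\zeta_P(Q)|\big).$$
These are the local self-intersection numbers of $D_t$ for the chosen tangent vectors. Their sum is a negative multiple of the Néron–Tate height of the class of $D_t$ (Néron, Faltings, Hriljac; see [Gr]). Hence
$$\sum_v\mathcal E_v(D_t)\le0.\tag{3}$$

We bound $\mathcal E_v:=\sum_{t\ \rm regular}\mathcal E_v(D_t)$ from below. Put
$$\Lambda_v=N\sum_{x\in T\setminus B}\log\frac1{r_v(x)}.$$
By (2), $\sum_v\Lambda_v=O(N^2)$.

For $P$ in the support of $D_t$ with $\psi P=x$, put $r_P=\min(r_v(x),r_v(x+t))$. If $v\mid\ell$, replace $r_P$ by $\min(r_P,1/2)$. Let $U_P$ be the sheet through $P$ above $U(x,r_P)$, with coordinate $z_P=z(\psi(\cdot)-x)$.

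**Step 2: finite places.** The discs $U_P\subset X_t$ are disjoint. Let $\phi_0$ equal $a_P\log(r_P/|z_P|)$ on each $U_P$ and $0$ elsewhere. The function $u=g-\phi_0$ is constant on each $U_P$, and $-\Delta u=\sum a_P\delta_{\partial U_P}$.

The functions $u$ and $\phi$ used here are piecewise affine on a finite subgraph and locally constant off it. On such functions the Dirichlet form $\langle u,\phi\rangle=\int\phi\,(-\Delta u)$ is symmetric and positive semidefinite; see [Th]. We get
$$\mathcal E_v(D_t)=\sum_Pa_P^2\log\frac{r_P}{|c_v|}+\langle u,u\rangle.\tag{4}$$
The first term, summed over regular $t$ and finite $v$, is at least $-O(N^2)$. For $v\nmid\ell$ we discard the second term.

Let $v\mid\ell$. On $E^{\rm an}$ define
$$\theta=\sum_{x\in T}\log\frac{\rho}{\max(|z(\cdot-x)|,1/2)},$$
where each term is extended by zero outside $U(x,\rho)$. On each $U(x,1/2)$ with $x\in T$, this function has the constant value
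$$\theta_0=\gamma_v(\rho)+\log(2\rho)\ge\gamma.$$
On the open set $\mathcal U=\bigcup_{x\in T}U(x,\rho)$ we have $-\Delta\theta=\sum_{x\in T}\delta_{\partial U(x,1/2)}$.

By flatness, $\tilde a(y,y')=w_v(y)w_v(y')$ extends to a locally constant function on $\psi^{-1}\mathcal U$. Put $\phi=\tilde a\cdot\psi^*\theta$, extended continuously by zero. Pull-back commutes with $\Delta$, and $\tilde a$ vanishes at the ramified points above $T$. Therefore
$$\langle u,\phi\rangle=\theta_0\sum_Pa_P\tilde a_P,\qquad\langle\phi,\phi\rangle=\theta_0\sum_P\tilde a_P^2,$$
with $P$ running over $\psi^{-1}T$. It follows that
$$\langle u,u\rangle\ge2\langle u,\phi\rangle-\langle\phi,\phi\rangle=\theta_0\sum_P\big(a_P^2-(a_P-\tilde a_P)^2\big).$$

Our hypothesis gives $\|w\otimes w-w_v\otimes w_v\|\le\frac9{16}\|w\|^2$. Summing over regular $t$, we find for large $N$ that
$$\sum_t\langle u,u\rangle\ \ge\ \theta_0\big(\tfrac12\|w\|^4-O(N)\big)\ \ge\ \gamma N^2/64.$$
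The places above $\ell$ have total weight $1$. So (4) gives
$$\sum_{v\ \rm finite}\mathcal E_v\ \ge\ \gamma N^2/64-O(N^2).\tag{5}$$

**Step 3: infinite places.** Give $E(\mathbb C)$ the metric $|\omega|$ and pull it back to every $X_t$, regular or not. For an unramified point $P$, let $R_P$ be the solution of
$$(1-\Delta)R_P=\delta_P,$$
where the point mass is normalized by $\Delta\log|z_P|=\delta_P$. We read this as an equation of 2-forms, so it makes sense at ramification points.

The solution is unique and smooth off $P$. It is nonnegative by the maximum principle. Moreover $R_P+\log|z_P|$ is continuous at $P$. Let $\kappa(P,P)$ be its value there, and put $\kappa(P,Q)=R_P(Q)$ for $Q\ne P$. If $R$ is the corresponding function for $0\in E$, uniqueness gives, for an unramified fibre,
$$\sum_{\psi P=x}R_P=R(\psi(\cdot)-x).\tag{6}$$

*(a) Comparison.* Let $t$ be regular. Put $R_D=\sum a_PR_P$ and $u=g-R_D$. Then $-\Delta u=R_D$, and Green's formula gives
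$$\int u\sum_P a_P\delta_P=\int gR_D=\int|\nabla u|^2+\int R_D^2\ \ge0.$$
Hence $\mathcal E_v(D_t)\ge\sum_{P,Q}a_Pa_Q\kappa(P,Q)$.

*(b) Pairs in one fibre.* The maximum principle on $U_P$ gives $R_P\ge R(z_P)-\max_{|z|=r_P}R$. So $\kappa(P,P)\ge\log r_P-O(1)$. By (6), the sum of $\kappa(Q,P)$ over the points $Q$ in the fibre of $P$ is a constant, and its terms with $Q\ne P$ are nonnegative. Each term is therefore $O(1+\log(1/r_P))$. The pairs with $\psi P=\psi Q$ thus contribute $O(N^2+\Lambda_v)$ in total, over all $t$.

*(c) Irregular $t$.* Since $R$ has only a logarithmic singularity, $\sum_{0\ne h\in H}R(h)=O(N)$. By (6), the pairs with $\psi P\ne\psi Q$ on any one curve $X_t$ contribute $O(N^2)$. We may therefore include such pairs for the irregular $t$, at a cost of $O(N^2)$.

*(d) Positivity.* We claim that for every nonzero $h\in H$,
$$\sum_{t\in H}\ \sum_{\substack{P,Q\in X_t\\ \psi Q=\psi P+h}}a_Pa_Q\,\kappa(P,Q)\ \ge\ 0.\tag{7}$$

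Let $\Omega=\{0\}\cup(B-T)$. For $s\in E(\mathbb C)\setminus\Omega$, define a matrix $\mathbf M(s)$ indexed by $\pi^{-1}(T+s)$ as follows. If $\pi y=x+s$ and $\pi y'=x'+s$ with $x,x'\in T$, then $(y,y')\in X_{x'-x}$, and we put
$$\mathbf M(s)_{y,y'}=\sum_{P\in X_{x'-x},\ \psi P=x}a_PR_P(y,y').$$
The matrix is symmetric, because exchanging coordinates is an isometry $X_t\to X_{-t}$. If we continue the indices locally in $s$, then $\Delta\mathbf M=\mathbf M$.

The entries are bounded outside any neighbourhood of $0$. Near $0$,
$$\mathbf M(s)=-\log|z(s)|\;ww^{\mathsf T}+O(1),$$
where $w$ is continued along the sheets through its support and by zero on the other sheets. So the least eigenvalue $m(s)$ of $\mathbf M(s)$ is continuous and bounded below.

Put $R_\Omega=\sum_{b\in\Omega}R(\cdot-b)$, which tends to $+\infty$ at $\Omega$. Suppose that $m+\varepsilon R_\Omega$ takes a negative value for some $\varepsilon>0$. It then attains a negative minimum at some $s_0\notin\Omega$. Let $\mathbf e$ be a unit eigenvector for $m(s_0)$. The function
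$$\Phi=\mathbf e^{\mathsf T}\mathbf M\,\mathbf e+\varepsilon R_\Omega$$
has a local minimum at $s_0$, yet $\Delta\Phi(s_0)=\Phi(s_0)<0$. This is impossible. Letting $\varepsilon\to0$ shows that $\mathbf M(s)$ is positive semidefinite.

Since $T+h=T$, we may also continue $w$ to a vector indexed by $\pi^{-1}(T+s)$ for $s$ near $h$. As $s\to h$, the nonnegative number $w^{\mathsf T}\mathbf M(s)w$ tends to the left side of (7). This proves the claim.

Together, (a)–(d) give $\mathcal E_v\ge-O(N^2+\Lambda_v)$ at infinite places. Combining this with (3) and (5), we get
$$0\ge\gamma N^2/64-O(N^2).$$
Hence $\gamma=O(1)$. ∎

## 5. Proof of Theorem A(1)

After removing the maximal étale subcover, we may assume that $\pi:Y\to E$ is fully ramified of degree $d\ge2$ and that $E$ is semistable. By Theorem A(2), we may assume that $E$ has no CM and only finitely many supersingular places.

By Serre's open image theorem [Se2], each $G_p$ is open in $\operatorname{GL}(T_pE)$, and $\operatorname{Gal}(L/K)$ contains $\prod_{p\notin\Sigma}\operatorname{GL}(T_pE)$ for some finite set $\Sigma\ni2$.

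Suppose that points $y_i\in Y(L)$ lie above distinct torsion points $x_i$. We construct weights contradicting Proposition 4.1.

### Case 1: for every $p$, the orders of the $x_{i,p}$ are bounded

The orders of the $x_i$ then have arbitrarily large prime factors. Pass to a subsequence on which the $\Sigma$-part of $x_i$ is a constant $t$.

We first enlarge the cover so that Galois orbits cannot fill its fibres. As in Lang's approach to the Manin–Mumford conjecture, we use a homothety. Let $\sigma\in\operatorname{Gal}(L/K)$ act as $2$ at the primes outside $\Sigma$ and as $1$ at those in $\Sigma$. It is central, and $\sigma x_i=\alpha(x_i)$ for $\alpha(x)=2x-t$.

Infinitely many of the points $\tilde y_i=(y_i,\sigma y_i)$ lie on the normalization $Z$ of one component of $Y\times_E\alpha^*Y$. We keep only these. By centrality, every Galois element fixing $y_i$ fixes $\tilde y_i$. Factor $Z\to E$ as a fully ramified cover $\pi':Z\to E'$ of degree $d'$, followed by an isogeny.

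We claim that $d'\ge2d$. The connected cover $\alpha^*Y$ has four times as many branch points as $Y$, so one of them is not a branch point of $Y$. The local monodromies at this point generate a normal subgroup. It acts trivially on the fibre of $Y$. It acts nontrivially on the fibre of $\alpha^*Y$, hence without fixed points, by normality and transitivity. The group generated by all local monodromies is transitive on the fibre of $Y$. So its orbits on the product of the fibres have at least $2d$ elements, as claimed.

Enlarge $K$ and use the notation of §4 for $\pi'$. Choose $i$ so that $x'=\pi'(\tilde y_i)$ has $\ell$-part of order $\ell^k>1$ for a very large prime $\ell$. Then $G_\ell=\operatorname{GL}(T_\ell E')$. Put
$$T=x'+E'[\ell^k],\qquad T^*=G_\ell\,x',\qquad S=G_\ell\,\tilde y_i.$$
The set $T^*\subset T$ has $(1-\ell^{-2})N$ points and avoids $B$. Above each of its points, $S$ has the same number $r$ of points, with $1\le r\le d\le d'/2$.

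Let $w=\mathbf 1_S-r/d'$ above $T^*$, and $w=0$ elsewhere. This weight is balanced, and
$$\|w\|^2=|T^*|\,r(1-r/d')\ge N/4.$$

Let $v\mid\ell$. Since $\ell$ is large, it is unramified in $K$, and $E'$ has good ordinary reduction at $v$. Also, $\pi'$ splits over each residue disc not meeting $B$, and the sheets are distinguished by the residue of $f$. Inertia therefore preserves each such sheet. It also preserves $w$, because it acts on $L$ through $G_\ell$.

Choose an inertia element $\tau$ whose cyclotomic character $\chi$ topologically generates $\mathbb Z_\ell^\times$. In suitable coordinates it acts on $E'[\ell^k]$ by
$$(a,b)\mapsto(\chi a,b),$$
and the residue discs are the sets where $b$ is constant. So in each residue disc, $\tau$ permutes transitively the points of $T$ with $a$ a unit. On each sheet, $w$ is therefore constant outside a proportion $1/\ell$ of the points.

Let $w_v$ take this constant value on the sheet, and let it vanish above the residue discs that meet $B$. Then $w_v$ is $(v,1)$-flat, and
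$$\|w-w_v\|^2\le4d'\big(N/\ell+|B|N/\ell^k\big).$$
For large $\ell$ the hypotheses of Proposition 4.1 hold. But (1) gives $\gamma=k\log\ell>C_*$, a contradiction.

### Case 2: for some $p$, the order $p^{k_i}$ of $x_{i,p}$ is unbounded

Here $p$ may be a prime of bad reduction for the cover, so Proposition 3.2 does not suffice. Assume $k_i\to\infty$.

Take $a,b$ from Lemma 2.1. Replace $Y$ by $[p^b]^*Y$, replace $x_i$ by a point $x_i'$ with $p^bx_i'=x_i$, and replace $y_i$ by $(x_i',y_i)$. Enlarge $K$ so that $E[p^a]$ is rational and $Y$ has semistable reduction. Lemma 2.1 now says that
$$\pi\text{ is injective on }S_i=G_p\,y_i.\tag{8}$$

**Lemma 5.1.** Fix $s_0>0$ and put $\rho=p^{-s_0}$. For $i$ large, the following holds for all $v\mid p$ and all $y\in S_i$. Some connected component of $\pi^{-1}U(\pi y,\rho)$ maps isomorphically onto $U(\pi y,\rho)$ and contains every point of $S_i$ above that disc.

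*Proof.* There are finitely many $v$ up to conjugacy, so fix one. Write $k=k_i$ and $x=\pi y$. The wild inertia group $W$ acts trivially on $E_{p'}$, so it preserves $S_i$.

In a semistable model of $Y$, the formal fibre containing $y$ is an open disc or annulus over $\breve K$. For each formal fibre, fix a $\breve K$-coordinate $u$ identifying it with $\{|u-1|<1\}$ or with a standard annulus. Put $\zeta=u/u(y)-1$. For $s\ge0$, let $V_y(s)$ be the disc $\{\nu(\zeta)>s\}$ in this fibre. Two discs $V_y(s)$ and $V_{y'}(s)$ are equal or disjoint. Put
$$m_y(s)=|Wy\cap V_y(s)|,\qquad n(s)=|\{h\in\hat E[p^k]:\nu(z(h))>s\}|.$$

Let $\varpi$ be a uniformizer of $\breve K(y)$, and $\mathfrak d$ the different of this field over $\breve K$. Writing $u(y)$ as a power of $\varpi$ times a unit of $\mathcal O_{\breve K}[\varpi]$, we see that
$$\nu\big(\tau u(y)/u(y)-1\big)\ge\nu(\tau\varpi/\varpi-1)\qquad(\tau\in W).$$
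The sum of $\nu(\tau\varpi/\varpi-1)$ over all nontrivial embeddings $\tau$ of $\breve K(y)$ over $\breve K$ is at least $\nu(\mathfrak d)-1$. Only the embeddings induced by $W$ contribute to it. Since $\breve K(y)\supset\breve K(x_p)$, Lemma 2.2(b) gives
$$\int_0^\infty(m_y(s)-1)\,ds\ge k-c,$$
with $c>0$ independent of $i$ and $y$. On the other hand, (1) gives $\int_0^\infty(n(s)-1)\,ds=k$.

An analytic map from an open disc to $E$ lands in one coset of $\hat E$. For good reduction this follows from Lüroth's theorem, and otherwise from Tate's uniformization. So on $V_y(0)$ we have
$$z(\pi(\cdot)-x)=a_1\zeta+a_2\zeta^2+\cdots,\qquad\nu(a_j)\ge0.$$
With (8), this yields
$$m_y\le n,\qquad\int_0^\infty(n-m_y)\,ds\le c,\qquad m_y(s)\le n(2s)\ \text{ for }s\le\nu(a_1).\tag{9}$$

Let $n_\infty(s)$ be the limit of $n(s)$ as $k\to\infty$. It is finite for $s>0$, and by (1) its integral diverges at $0$. Fix $0<\varepsilon<s_0/2$ with $\int_\varepsilon^{s_0/2}n_\infty>4c$. For large $k$ we have $n=n_\infty$ on $[\varepsilon,\infty)$, while $\int_0^\varepsilon n\to\infty$.

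If $\nu(a_1)\ge\varepsilon$, then (9) would give
$$c\ge\int_0^\varepsilon\big(n(s)-n(2s)\big)ds=\frac12\int_0^\varepsilon n-\frac12\int_\varepsilon^{2\varepsilon}n,$$
which is false for large $k$. So $\nu(a_1)<\varepsilon$. Thus $\pi$ maps $V_y(\varepsilon)$ isomorphically onto a disc containing $U(x,\rho)$. The preimage of $U(x,\rho)$ in $V_y(\varepsilon)$ is a connected component of $\pi^{-1}U(x,\rho)$.

Let $y'\in S_i$ lie above $U(x,\rho)$. By (9), the integral of $n$ over the set where $m_y\le n/2$ is at most $2c$, and likewise for $y'$. So there is $s\in[\varepsilon,s_0/2]$ at which both $m_y(s)$ and $m_{y'}(s)$ exceed $n(s)/2$.

The sets $Wy\cap V_y(s)$ and $Wy'\cap V_{y'}(s)$ map injectively into the same set
$$x+\{h\in\hat E[p^k]:\nu(z(h))>s\},$$
which has $n(s)$ elements. Their images meet, so by (8) the sets themselves meet. Hence $y'\in V_{y'}(s)=V_y(s)\subset V_y(\varepsilon)$, as required. ∎

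To finish Case 2, choose $j$ with $j\log p>C_*$ and put $H=E[p^j]$. By (1), we can choose $\rho\in(1/2,1)$ with $\gamma_v(\rho)>C_*$ for all $v\mid p$.

Since $G_p$ is open, for large $i$ the coset $T=x_i+H$ lies in $G_px_i$. It also avoids $B$. By (8), the function $w=\mathbf 1_{S_i}-1/d$ on $\pi^{-1}(T)$ is a balanced weight with
$$\|w\|^2=N(1-1/d)\ge N/2.$$
By Lemma 5.1, it is $(v,\rho)$-flat for every $v\mid p$. This contradicts Proposition 4.1 and completes the proof of Theorem A. ∎
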